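\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb}
\usepackage{theorem}

\theoremstyle{change}
\theoremheaderfont{\scshape}
{\theorembodyfont{\slshape}
\newtheorem{theorem}{Theorem.}[section]
\newtheorem{proposition}[theorem]{Proposition.}
\newtheorem{lemma}[theorem]{Lemma.}
\newtheorem{corollary}[theorem]{Corollary.}}
{\theorembodyfont{\rmfamily}
\newtheorem{example}[theorem]{Example.}
\newtheorem{definition}[theorem]{Definition.}}

\def\proof{\noindent{\sc Proof.}\enspace}
\def\endproof{\quad$\square$\par\bigskip}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Families of Curves without Smooth Flat Models%
\footnote{\small {\it Mathematics Subject Classification.}\enspace
14D06, 14E15, 14E30, 14H10.}}
\author{Claude}
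\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We ask whether a fibration of complex varieties can be made flat by
birational modifications while its total space is kept smooth. This is known
to be possible for conic bundles and for elliptic threefolds with a section.
We prove that it fails for families of curves of every genus $g\ge2$ over a
surface, even if the total space may have terminal singularities and the base
may be any normal surface. The same happens for all base dimensions at least
two and all positive fibre dimensions. We also show that over a smooth base,
families of curves of genus one can force arbitrarily small log discrepancies.
\end{abstract}

\section*{Introduction}

\noindent
A variety defined over the function field of a complex curve always has a
smooth flat model. That is, up to birational equivalence it is the generic
fibre of a flat morphism $f\colon X\to Y$ of smooth complete varieties. Over a
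base of higher dimension one can still achieve smoothness by resolution of
singularities, and flatness by the theorem of Raynaud and Gruson \cite{RG}.
But each of these operations may destroy the result of the other. In this
article we study whether both properties can be obtained at once, mainly when
the fibres are curves.

There are two classical positive answers. V.~G.~Sarkisov \cite{Sa} constructed
smooth flat models for curves of genus zero. R.~Miranda \cite{Mi} did so for
elliptic curves over the function field of a surface, by blowing up the base
until only harmless collisions of singular fibres remain. For threefolds
fibred in curves of genus one without a section, equidimensional models with
terminal singularities over a possibly singular surface were obtained by
A.~Grassi \cite{Gr} and N.~Nakayama \cite{Na}. To our knowledge it has
remained open whether any of these results extends to curves of higher genus.

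For arbitrary fibrations, D.~Abramovich and K.~Karu \cite{AK} constructed flat
models with smooth base and toroidal total space. After a small modification
the total space has quotient singularities, and so it is log terminal. It can
even be made smooth if one allows a finite extension of the function field of
the base (see \cite{dJ} for curves and \cite{ALT} in general). On the negative
side, S.~Abhyankar \cite{Ab2} showed that a generically finite morphism of
surfaces cannot always be turned into a finite morphism of smooth surfaces. By
\cite{AG} this occurs for cyclic covers of every degree greater than three.

We will show that Miranda's theorem has no analogue in any genus $g\ge2$, not
even in the weaker form considered by Grassi and Nakayama. Our main result is
the following (see Corollary~\ref{curves}):

\bigskip

\noindent{\sc Theorem.\enspace}
{\sl For every $g\ge2$ there is a curve of genus $g$ over $\CC(s,t)$, having a
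rational point, with the following property. If it is the generic fibre of a
morphism $f\colon X\to Y$ of complete normal varieties and $X$ has at most
terminal singularities, then $f$ contracts a surface to a point.}

\bigskip

Here $Y$ is not required to be smooth or to dominate a given surface, and $f$
need not be projective. In Corollary~\ref{all dimensions} we obtain such
examples for all base dimensions $d\ge2$ and all fibre dimensions $r\ge1$. Our
second result says that the log terminal singularities in the theorem of
Abramovich and Karu admit no uniform improvement (see
Corollary~\ref{epsilon}):

\bigskip

\noindent{\sc Theorem.\enspace}
{\sl For every $\varepsilon>0$ and every $d\ge2$ there is a curve of genus one
over a function field of dimension $d$ with the following property. If
$f\colon X\to Y$ is a flat model with $Y$ smooth and $K_X$ $\QQ$--Cartier,
then some exceptional divisor over $X$ has discrepancy less than
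$-1+\varepsilon$.}

\bigskip

For the proofs we attach to a canonical form on the generic fibre a boundary
divisor on every model of the base, in the spirit of the canonical bundle
formula \cite{FM}. Flatness then bounds the discrepancies of $X$ by those of
the base with this boundary. An elliptic curve has only one such boundary. In
higher genus there can be two, and they can impose incompatible conditions. To
arrange this we twist a constant curve by a cyclic extension in which two
branch divisors can never be separated. The use of such persistent
singularities of cyclic covers goes back to \cite{Ab2} and \cite{AG}.

Section~1 fixes the notation, and Section~2 contains the discrepancy
inequality. In Section~3 we compute the boundaries of cyclic twists, and in
Section~4 we study the collisions of their components. The first theorem is
proved in Section~5 and the second one in Section~6. Finally, in Section~7 we
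write down a curve of genus two for which the obstruction is visible in the
equation.

\section{Models and Canonical Forms}

All varieties are irreducible and defined over $\CC$. Let $K\subset L$ be
function fields of varieties, with $K$ algebraically closed in $L$.

\begin{definition}
A {\it model\/} of $K$ is a complete normal variety with function field $K$. A
{\it model\/} of $L/K$ is a morphism $f\colon X\to Y$ from a model of $L$ to a
model of $K$ that induces the given inclusion. A prime divisor $E\subset X$ is
an {\it exceptional divisor of $f$\/} if $f(E)$ has codimension at least two
in $Y$.
\end{definition}

A flat model is equidimensional, and an equidimensional model has no
exceptional divisors. We will only use this last property.

By a {\it prime divisor of $K$\/} we mean a prime divisor $D$ on some model of
$K$, and we identify two of them if they define the same valuation $\ord_D$.
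If $D$ does not appear on the model $Y$, it is called {\it exceptional over
$Y$}. For a prime divisor $E$ of $L$, the restriction of $\ord_E$ to $K$ is
either trivial or of the form $e\cdot\ord_D$, with a prime divisor $D$ of $K$
and a positive integer $e=e(E/D)$. In the first case we call $E$ {\it
horizontal}, and in the second case we say that $E$ {\it lies over\/} $D$.

A {\it canonical form\/} of $L$ is a nonzero rational differential form $\eta$
of top degree. It has an order $\ord_E\eta$ along every prime divisor $E$ of
$L$. Let $X$ be a model on which $K_X=\Div\eta$ is $\QQ$--Cartier, and let
$\mu\colon X'\to X$ be a resolution on which $E$ appears. The {\it
discrepancy\/} $a(E,X)$ is the coefficient of $E$ in $\Div\eta-\mu^*K_X$. The
variety $X$ is {\it terminal\/} if $K_X$ is $\QQ$--Cartier and $a(E,X)>0$ for
all $E$ that are exceptional over $X$. Smooth varieties are terminal.

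Similarly, let $\Delta$ be a $\QQ$--divisor on a model $Y$ of $K$, and assume
that $Y$ is smooth or a surface. For a resolution $\pi\colon Y'\to Y$ the
discrepancies $a(D,Y,\Delta)$ are defined by
$$K_{Y'}=\pi^*(K_Y+\Delta)+\sum_D a(D,Y,\Delta)\,D\,.$$
On a normal surface $\pi^*$ denotes the numerical pullback of Mumford
\cite{Mu}. In both cases $\pi^*M$ has direct image $M$, and it has degree zero
on all curves contracted by $\pi$. We will use the negativity lemma (see
\cite{KM}, Lemma~3.39):

\begin{lemma}\label{negativity}
Let $\mu\colon X'\to X$ be a proper birational morphism of normal varieties,
and let $G$ be a $\QQ$--Cartier $\QQ$--divisor on $X'$ with $G\cdot\Gamma\le0$
for all curves $\Gamma$ contracted by $\mu$. If $\mu_*G$ is effective, then so
is $G$.\quad$\square$
\end{lemma}

For a valuation $\nu=c\cdot\ord_E$ with $c\in\QQ_{>0}$ we consider the {\it
weight\/}
$$\wt_\nu(\eta):=c\,(\ord_E\eta+1)\,,$$
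compare \cite{MN}. We need the following standard properties.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(W1)] $\wt_\nu(h\eta)=\nu(h)+\wt_\nu(\eta)$ for every nonzero function
$h$.
\item[(W2)] The weight does not change if $\nu$ is extended to a finite
extension field and $\eta$ is pulled back. This is the Hurwitz formula.
\item[(W3)] Let $\nu$ have a centre on a smooth variety. If $\eta$ is regular
at the generic point of the centre, then $\wt_\nu(\eta)>0$. If it has at most
a simple pole along a smooth divisor there, then $\wt_\nu(\eta)\ge0$.
\item[(W4)] Let $\nu$ be monomial in a regular system of parameters $z_1,z_2$
at a point of codimension two of a smooth variety. If $\eta$ generates the
canonical sheaf at that point, then $\wt_\nu(\eta)=\nu(z_1)+\nu(z_2)$.
\end{enumerate}

\section{The Boundary defined by a Canonical Form}

In this section we compare the singularities of the total space of a model
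with those of its base.

\begin{definition}\label{boundary}
Let $\delta$ assign to every prime divisor $D$ of $K$ a rational number
$0\le\delta(D)<1$, such that on every model $Y$ the sum
$\Delta_Y:=\sum_{D\subset Y}\delta(D)D$ is finite. We call $\delta$ a {\it
boundary\/} of $L/K$ if there are canonical forms $\eta$ of $L$ and $\theta$
of $K$, a function $\varphi\in K^*$ and a number $\lambda\in\QQ$ such that
with
$$m(D):=\ord_D\theta+\delta(D)+\lambda\ord_D\varphi$$
the following conditions hold:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(i)] $\ord_E\eta\ge0$ for every horizontal $E$.
\item[(ii)] $\ord_E\eta\ge e(E/D)\,m(D)$ whenever $E$ lies over $D$.
\item[(iii)] Over every $D$ there is an $E$ for which equality holds in (ii).
\end{enumerate}
A divisor $E$ as in (iii) will be called {\it minimal over $D$}.
\end{definition}

\begin{proposition}\label{inequality}
Let $\delta$ be a boundary of $L/K$, and let $f\colon X\to Y$ be a model
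without exceptional divisors. Assume that $K_X$ is $\QQ$--Cartier and that $Y$
is smooth or a surface. If $D$ is exceptional over $Y$ and $E$ is minimal over
$D$, then $E$ is exceptional over $X$ and
$$a(E,X)\;\le\;e(E/D)\,\bigl(a(D,Y,\Delta_Y)+\delta(D)\bigr)\,.$$
\end{proposition}

\proof The centre of $E$ on $X$ is mapped onto the centre of $D$ on $Y$, which
has codimension at least two. Since $f$ has no exceptional divisors, $E$ does
not appear on $X$.

Choose resolutions $\pi\colon Y'\to Y$ and $\mu\colon X'\to X$ on which $D$
and $E$ appear, such that $f$ lifts to a morphism $f'\colon X'\to Y'$. Take
$K_X=\Div\eta$ and $K_Y=\Div\theta$, and set
$$M:=K_Y+\Delta_Y+\lambda\Div\varphi\,,\qquad
G:=\mu^*K_X-(f')^*\pi^*M\,.$$
If a curve $\Gamma$ is contracted by $\mu$, then $\pi(f'(\Gamma))$ is a point.
Hence $G\cdot\Gamma=0$.

Next consider a prime divisor $E_1$ of $X$. If it dominates $Y$, then its
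coefficient in $G$ is $\ord_{E_1}\eta$, which is nonnegative by (i). Otherwise
$f(E_1)$ is a prime divisor $D_1$ of $Y$. Since $\pi$ is an isomorphism over
the generic point of $D_1$, the coefficient of $E_1$ is then
$\ord_{E_1}\eta-e(E_1/D_1)\,m(D_1)$, which is nonnegative by (ii). So $\mu_*G$
is effective, and by Lemma~\ref{negativity} so is $G$.

The coefficient of $D$ in $\pi^*M$ equals
$$c:=\ord_D\theta-a(D,Y,\Delta_Y)+\lambda\ord_D\varphi\,.$$
Because $G$ is effective, the coefficient of $E$ in $\mu^*K_X$ is at least
$e(E/D)\,c$. As $E$ is minimal over $D$, we obtain
$a(E,X)\le e(E/D)(m(D)-c)$. This is the assertion.
\endproof

\begin{corollary}\label{terminal}
If in addition $X$ is terminal, then
$$a(D,Y,\Delta_Y)>-\delta(D)$$
for every boundary $\delta$ of $L/K$ and every $D$ that is exceptional over
$Y$.\quad$\square$
\end{corollary}

\section{Cyclic Twists}

Let $V$ be a smooth projective variety with an automorphism $\sigma$ of order
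$N$, and set $\zeta:=\exp(2\pi i/N)$. Let $\varphi\in K^*$ be such that
$K':=K(w)$, where $w^N=\varphi$, has degree $N$ over $K$. We let $\sigma$ act
on $K'$ by $w\mapsto\zeta w$, on $\CC(V)$ by pullback, and diagonally on the
quotient field $L'$ of $K'\otimes_\CC\CC(V)$. The field of invariants
$L\subset L'$ is the {\it twist of $V$ by $\varphi$}.

It is the function field of a smooth projective $K$--variety that becomes
isomorphic to $V$ over $K'$. Every fixed point of $\sigma$ gives a
$K$--rational point of this variety.

Fix a canonical form $\theta$ of $K$. If $\omega$ is a regular canonical form
on $V$ with $\sigma^*\omega=\zeta^j\omega$, then
$$\eta:=w^{-j}\,\theta\wedge\omega$$
is invariant, and hence it is a canonical form of $L$.

\begin{lemma}\label{lower bound}
If $E$ is horizontal, then $\ord_E\eta\ge0$. If $E$ lies over $D$, then
$$\ord_E\eta+1\;\ge\;
e(E/D)\Bigl(\ord_D\theta+1-\frac jN\ord_D\varphi\Bigr)\,.$$
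\end{lemma}

\proof Extend $\ord_E$ to a valuation $\nu$ of $L'$. By (W2) we have
$\wt_\nu(\eta)=\ord_E\eta+1$. Let $S$ be a smooth model of $K'$. If $E$ is
horizontal, then the centre of $\nu$ on $S\times V$ dominates $S$. So $\eta$
is regular at its generic point, and the first claim follows from (W3).

Now let $E$ lie over $D$. Then $\nu$ restricts to $c\cdot\ord_{D'}$ on $K'$,
for some $c>0$ and some prime divisor $D'$. We may assume that $D'$ appears on
$S$. Near its generic point write $\theta=\rho^k\theta_0$, where $\rho$ is an
equation of $D'$ and $\theta_0$ generates the canonical sheaf. The centre of
$\nu$ on $S\times V$ is mapped onto $D'$, and
$\rho^{-1}\theta_0\wedge\omega$ has only a simple pole along $D'\times V$.
Using (W1), (W3) and then (W2), we get
$$\wt_\nu(\theta\wedge\omega)\ge c\,(k+1)=e(E/D)(\ord_D\theta+1)\,.$$
Since $\nu(w)=e(E/D)\ord_D(\varphi)/N$, the second claim follows.
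\endproof

We now specialize to $N=4$. Let $F$ be a smooth projective curve of genus at
least two. We call an automorphism $\sigma$ of $F$ of order four {\it mixed\/}
if it has fixed points $P_1$ and $P_{-1}$ such that $\sigma^*$ acts on the
cotangent line at $P_j$ by $i^j$.

\begin{example}\label{mixed}
Mixed automorphisms exist in every genus $g\ge2$. Let $F$ be the smooth model
of the curve $y^4=p(x)$, where
$$p(x)=\begin{cases}
x(x-1)^3\,q(x)^2,\quad\deg q=g, & \text{if $g$ is even,}\\
x(x+1)(x-1)^3(x-2)^3\,q(x)^2,\quad\deg q=g-3, & \text{if $g$ is odd.}
\end{cases}$$
Here $q$ has simple roots different from $-1,0,1,2$. The degree of $p$ is
divisible by four, so $x\colon F\to\PP_1$ is unramified over $\infty$. A root
of $p$ of odd multiplicity contributes $3$ to the degree of the ramification
divisor, and a double root contributes $2$. Hence $F$ has genus $g$.

Define $\sigma$ by $\sigma^*x=x$ and $\sigma^*y=iy$. The points over $x=0$ and
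$x=1$ are fixed. They have the local parameters $y$ and $(x-1)/y$, with
eigenvalues $i$ and $-i$.
\end{example}

We write $\{c\}=c-\lfloor c\rfloor$ for the fractional part of a real number
$c$.

\begin{proposition}\label{two boundaries}
Let $\sigma$ be a mixed automorphism of $F$. Let $B$ be a smooth projective
variety, possibly a point, that has a nonzero regular canonical form, and let
$\sigma$ act trivially on $B$. If $L$ is the twist of $F\times B$ by
$\varphi$, then both functions
$$\delta_j(D):=\Bigl\{\frac j4\ord_D\varphi\Bigr\}\,,\qquad j=\pm1\,,$$
are boundaries of $L/K$.
\end{proposition}

\proof Fix $j$, set $P:=P_j$, and choose a local parameter
$z\in{\cal O}_{F,P}$ with $\sigma^*z=i^jz$. The canonical system of $F$ has no
base points and is spanned by eigenforms. So some regular eigenform $\omega_F$
does not vanish at $P$. It is a unit multiple of $dz$ there, and therefore its
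eigenvalue is $i^j$. Let $\omega_B\ne0$ be a regular canonical form on $B$. We
check Definition~\ref{boundary} for
$\eta=w^{-j}\theta\wedge\omega_F\wedge\omega_B$ and $\lambda=-j/4$. With these
choices
$$m(D)=\ord_D\theta-\Bigl\lfloor\frac j4\ord_D\varphi\Bigr\rfloor$$
is an integer.

Condition (i) is part of Lemma~\ref{lower bound}. For $E$ over $D$ and
$e=e(E/D)$, the same lemma gives
$$\ord_E\eta-e\,m(D)\;\ge\;e\,(1-\delta_j(D))-1\;>\;-1\,.$$
The left hand side is an integer, so (ii) holds.

For (iii) we may assume that $B$ is a point, since in general we can pass from
a divisor $E$ to $E\times B$. Replacing $w$ by $hw$ and $\varphi$ by
$h^4\varphi$, with $h\in K^*$, does not change $L$ or $\delta_j$. It changes
both sides of (ii) by the same amount. So we may also assume that
$\frac j4\ord_D\varphi=\delta_j(D)$. Then $m(D)=\ord_D\theta$.

Extend $\ord_D$ to a valuation $\nu$ of $K'$. It is a multiple of $\ord_{D'}$
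for a prime divisor $D'$, with local equation $\rho$, on a smooth model $S$ of
$K'$. The ring $R:=K'\otimes_\CC{\cal O}_{F,P}$ has quotient field $L'$ and is
contained in $K'[[z]]$. We extend $\nu$ to $L'$ by setting
$$\nu\Bigl(\sum_l h_lz^l\Bigr):=\min_l\bigl(\nu(h_l)+l\,\delta_j(D)\bigr)$$
on $R$. For $\delta_j(D)>0$ this is the monomial valuation in $\rho,z$ at the
generic point of $D'\times\{P\}$ with $\nu(z)=\delta_j(D)$. For
$\delta_j(D)=0$ it is a multiple of $\ord_{D'\times F}$. In both cases it is a
multiple of the valuation of a prime divisor, and (W1), (W2) and (W4) yield
$$\wt_\nu(\eta)=-\nu(w^j)+(\ord_D\theta+1)+\nu(z)=\ord_D\theta+1\,.$$

The function $u:=zw^{-j}$ is invariant and satisfies $\nu(u)=0$. An invariant
element of $R$ has an expansion $\sum g_lu^l$ with $g_l\in K$, and its value
is $\min_l\ord_Dg_l$. Every element of $L$ is a quotient of two such elements.
So $\nu$ takes integer values on $L$, and it extends $\ord_D$. This means that
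$\nu|_L=\ord_E$ for a prime divisor $E$ with $e(E/D)=1$. By (W2) we have
$\ord_E\eta=\ord_D\theta=m(D)$, and this proves (iii).
\endproof

\section{Collisions of Branch Divisors}

In this section let $K=\CC(t_1,\dots,t_d)$ with $d\ge2$, and set
$$s:=t_1\,,\qquad\tau:=t_1^{d+1}+\dots+t_d^{d+1}-1\,.$$
Let $T$ be the prime divisor of $K$ given by $\tau=0$. In $\PP_d$ it is a
smooth hypersurface with trivial canonical bundle, and so it is not ruled. We
have $\ord_Ts=0$, and the hyperplane $s=0$ is transversal to $T$. We fix a
discrete valuation $v$ of $\CC(T)$ with $v(s|_T)=1$.

We first show that $T$ cannot be separated from the zeros and poles of $s$.

\begin{lemma}\label{collision}
Let $Y$ be a smooth model of $K$ and let $n\ge2$. Then $T$ appears on $Y$, and
the centre of $v$ on $T\subset Y$ lies on a prime divisor $D_0\subset Y$ such
that $\ord_{D_0}s$ is not divisible by $n$.
\end{lemma}

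\proof Every exceptional divisor over a smooth variety is ruled (see
\cite{Ab1}), and so $T$ appears on $Y$. Suppose that $n$ divides $\ord_Ds$ for
all prime divisors $D$ through the centre of $v$. The local ring of $Y$ at
this centre is factorial. Hence $s=uh^n$, where $u$ is a unit of this ring and
$h\in K^*$. Then $\ord_Th=0$, and we obtain $1=v(s|_T)=n\,v(h|_T)$. This is
impossible.
\endproof

Now set $\varphi:=s\tau^2$, and define $\delta_1$ and $\delta_{-1}$ as in
Proposition~\ref{two boundaries}. We have
\begin{equation}\label{values}
\delta_1(T)=\delta_{-1}(T)=\tfrac12\,,
\end{equation}
and if $\ord_Ds$ is odd, then one of the numbers $\delta_1(D)$,
$\delta_{-1}(D)$ equals $\frac14$ and the other one equals $\frac34$. For
every $D$ the sum $\delta_1(D)+\delta_{-1}(D)$ is $0$ or $1$. On a given model
$Y$ we denote the two corresponding divisors by $\Delta_1$ and $\Delta_{-1}$.

\begin{proposition}\label{incompatible}
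Let $Y$ be a model of $K$ that is smooth or a surface. Then there are an index
$j=\pm1$ and an exceptional divisor $D$ over $Y$ with
$a(D,Y,\Delta_j)\le-\delta_j(D)$.
\end{proposition}

\proof Suppose on the contrary that
\begin{equation}\label{strict}
a(D,Y,\Delta_j)>-\delta_j(D)
\end{equation}
for both $j$ and all exceptional $D$. Let $\pi\colon Y'\to Y$ be the identity
if $Y$ is smooth, and the minimal resolution otherwise. By
Lemma~\ref{collision}, the divisor $T$ meets a prime divisor $D_0\subset Y'$
for which $\ord_{D_0}s$ is odd. Let $Z$ be an irreducible component of
$T\cap D_0$. It has codimension two in $Y'$. We distinguish two cases.

First assume that $\pi$ is an isomorphism at the generic point of $Z$. Let $D$
be the divisor obtained by blowing up that point. Then
$$a(D,Y,\Delta_j)=1-\mult_Z\Delta_j\,.$$
The divisor $\Delta_j-\frac j4\Div\varphi$ is integral, and
$\ord_D\varphi=\mult_Z\Div\varphi$. Hence
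$\delta_j(D)=\{\mult_Z\Delta_j\}$. So (\ref{strict}) says that
$\lfloor\mult_Z\Delta_j\rfloor<1$, that is $\mult_Z\Delta_j<1$, for both $j$.
But $\Delta_1+\Delta_{-1}\ge T+D_0$ has multiplicity at least two along $Z$.
This is a contradiction.

In the remaining case $Y$ is a surface and the point $Z$ lies on a
$\pi$--exceptional curve. Write
$$\pi^*(K_Y+\Delta_j)=K_{Y'}+\Theta_j\,.$$
A curve $D$ that is not exceptional has coefficient $\delta_j(D)$ in
$\Theta_j$. As $\pi$ is minimal, $K_{Y'}$ has nonnegative degree on all
exceptional curves. So Lemma~\ref{negativity} applies to the exceptional part
of $\Theta_j$ and shows that $\Theta_j$ is effective.

Let $C$ be an exceptional curve, let $b_j$ be its coefficient in $\Theta_j$,
and set $k:=-C^2>0$. By (\ref{strict}) we have $b_j<\delta_j(C)<1$. The
adjunction formula gives
$$0=(K_{Y'}+\Theta_j)\cdot C
=2p_a(C)-2+k\,(1-b_j)+(\Theta_j-b_jC)\cdot C\,.$$
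It follows that $p_a(C)=0$. In particular $T$, which has genus one, is not
exceptional. Moreover $k\ge2$ by minimality of $\pi$, and therefore
\begin{equation}\label{adjunction}
(\Theta_j-b_jC)\cdot C=2-k\,(1-b_j)\le2b_j<2\,\delta_j(C)\,.
\end{equation}

If $D_0$ is exceptional, take $C=D_0$ and choose $j$ with
$\delta_j(D_0)=\frac14$. The curve $T$ meets $C$, so by (\ref{values}) the
left hand side of (\ref{adjunction}) is at least $\frac12$. This contradicts
(\ref{adjunction}).

If $D_0$ is not exceptional, take any exceptional curve $C$ through $Z$. Both
$T$ and $D_0$ have coefficient one in $\Theta_1+\Theta_{-1}$. Adding
(\ref{adjunction}) for $j=1$ and $j=-1$, we obtain
$$2\le(T+D_0)\cdot C<2\,\bigl(\delta_1(C)+\delta_{-1}(C)\bigr)\le2\,.$$
This is again a contradiction.
\endproof

\section{Models with Terminal Singularities}

We can now combine the previous sections. We keep the notation $K$, $s$ and
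$\tau$ of Section~4. Since $s\tau^2$ has a simple zero, its fourth root
generates an extension of $K$ of degree four.

\begin{theorem}\label{main}
Let $F$ and $B$ be as in Proposition~\ref{two boundaries}, and let $L$ be the
twist of $F\times B$ by $s\tau^2$. Let $f\colon X\to Y$ be a model of $L/K$
with $X$ terminal. If $d=2$, or if $Y$ is smooth, then $f$ has an exceptional
divisor.
\end{theorem}

\proof By Proposition~\ref{two boundaries}, both $\delta_1$ and $\delta_{-1}$
are boundaries of $L/K$. If $f$ had no exceptional divisor,
Corollary~\ref{terminal} would apply to both of them. This is excluded by
Proposition~\ref{incompatible}.
\endproof

\begin{corollary}\label{curves}
Let $g\ge2$, and let $p$ be the polynomial of Example~\ref{mixed}. The smooth
projective curve over $\CC(s,t)$ defined by
$$s\,(s^3+t^3-1)^2\,y^4=p(x)$$
has genus $g$ and a rational point. Every model $f\colon X\to Y$ of this curve
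with $X$ terminal contracts a surface to a point. In particular, the curve has
no smooth flat model.
\end{corollary}

\proof The twist of $y^4=p(x)$ by $\varphi$ is generated over $K$ by $x$ and
$y/w$. So it is the function field of the given curve, and we can apply
Theorem~\ref{main} with $d=2$ and $B$ a point.
\endproof

For smooth bases, Theorem~\ref{main} already covers rational function fields
of every dimension $d\ge2$. In order to admit singular bases of higher
dimension we multiply with an abelian variety $A$. For any function field $K$
let $K_A$ denote the quotient field of $K\otimes_\CC\CC(A)$.

\begin{lemma}\label{product}
Let $f\colon X\to Y$ be a model of $L_A/K_A$ without exceptional divisors,
such that $X$ is log terminal. Then there is a model $f_a\colon X_a\to Y_a$ of
$L/K$ without exceptional divisors, such that $K_{X_a}$ is $\QQ$--Cartier and
the smallest discrepancy of an exceptional divisor over $X_a$ is at least that
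over $X$. If $Y$ is smooth, then so is $Y_a$.
\end{lemma}

\proof A rational map from a complete log terminal variety to a complete
variety without rational curves is a morphism (see \cite{HM}, Corollary~1.7).
So we have a morphism $X\to A$. We replace $Y$ by the normalization of the
graph of the rational map from $Y$ to $A$. This creates no exceptional
divisors of $f$, and it changes nothing if $Y$ is smooth. Now $f$ is a
morphism over $A$.

For general $a\in A$, the fibres $X_a$ and $Y_a$ are normal and give a model
of $L/K$. The assertion on discrepancies follows by restricting a log
resolution of $X$ to the general fibre (compare \cite{KM}, Lemma~5.17). The
assertion on $Y_a$ follows from generic smoothness.

Finally, let $W\subset X$ be the closed set of points at which the fibre of
$f$ has dimension greater than $\dim X-\dim Y$. The absence of exceptional
divisors is equivalent to $W$ having codimension at least two. For general
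$a$, the set $W\cap X_a$ then has codimension at least two in $X_a$.
\endproof

\begin{corollary}\label{all dimensions}
For all $d\ge2$ and $r\ge1$ there is a smooth projective variety of dimension
$r$ over a function field of dimension $d$ that has no equidimensional model
$f\colon X\to Y$ with $X$ terminal. For $r=1$ it can be chosen to be a curve
of any given genus $g\ge2$ with a rational point.
\end{corollary}

\proof Take $L/K$ as in Theorem~\ref{main}, with $K$ of dimension two and $B$
an abelian variety of dimension $r-1$. Let $A$ have dimension $d-2$. By
Lemma~\ref{product}, the extension $L_A/K_A$ has the required property.
\endproof

\section{Curves of Genus One}

A curve of genus one has only one regular canonical form up to scalars. But if
it has no rational point, multiple fibres can occur, and over a smooth base
they may force bad singularities.

Let $K=\CC(s,t)$, and let $\tau$, $T$ and $v$ be as in Section~4. Fix a prime
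number $n\ge5$, an elliptic curve $V$, and a translation $\sigma$ of $V$ of
order $n^2$. Let $L$ be the twist of $V$ by
$$\varphi:=\tau^n/s\,.$$
For a prime divisor $D$ of $K$, the ramification index of $K'/K$ along $D$ is
$$e_D:=n^2/\gcd(n^2,\ord_D\varphi)\in\{1,n,n^2\}\,.$$

\begin{lemma}\label{translation}
The function $\delta(D):=1-1/e_D$ is a boundary of $L/K$. Over every $D$ there
is a minimal divisor $E$ with $e(E/D)=e_D$.
\end{lemma}

\proof Let $\omega$ be the invariant form on $V$, and take
$\eta=\theta\wedge\omega$ and $\lambda=0$. Let $Y$ be a model on which $D$
appears, and let $S$ be its normalization in $K'$. The group generated by
$\sigma$ acts freely on the complete variety $S\times V$. Hence $L'/L$ is
unramified along every prime divisor, and so $e_D$ divides $e(E/D)$ for every
$E$ over $D$. Lemma~\ref{lower bound} now gives condition (i) of
Definition~\ref{boundary}, as well as
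$$\frac{\ord_E\eta}{e(E/D)}\ge\ord_D\theta+1-\frac1{e(E/D)}
\ge\ord_D\theta+\delta(D)\,.$$
Let $D'\subset S$ be a prime divisor over $D$, and let $E$ be the image of
$D'\times V$ in the quotient. Then $e(E/D)=e_D$, and by (W2) we have
$\ord_E\eta+1=e_D(\ord_D\theta+1)$. So $E$ is minimal.
\endproof

\begin{theorem}\label{genus one}
Let $f\colon X\to Y$ be a model of $L/K$ without exceptional divisors, such
that $Y$ is smooth and $K_X$ is $\QQ$--Cartier. Then there is an exceptional
divisor $E$ over $X$ with $a(E,X)\le-1+2/n$.
\end{theorem}

\proof Set $\Delta:=\Delta_Y$. Let $D$ be exceptional over $Y$, and choose $E$
as in Lemma~\ref{translation}. Proposition~\ref{inequality} gives
$a(E,X)+1\le e_D\,(a(D,Y,\Delta)+1)$. So it suffices to find $D$ with
\begin{equation}\label{goal}
e_D\,\bigl(a(D,Y,\Delta)+1\bigr)\le2/n\,.
\end{equation}

Let $P\in T\subset Y$ be the centre of $v$. By Lemma~\ref{collision} it lies
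on a curve $D_0$ such that $n$ does not divide $\ord_{D_0}s$. We have $e_T=n$
and $e_{D_0}=n^2$. So both curves belong to the support of $\Delta$. Note that
all nonzero coefficients of $\Delta$ are at least $\frac45$.

If the support of $\Delta$ has multiplicity at least three at $P$, let $D$ be
obtained by blowing up $P$. Then $a(D,Y,\Delta)+1\le2-3\cdot\frac45<0$.
Otherwise $T$ and $D_0$ are smooth at $P$, and they are the only components of
$\Delta$ through $P$. If they are tangent, we blow up $P$ and then the common
point of their strict transforms over $P$. The second exceptional curve $D$
satisfies $a(D,Y,\Delta)+1\le3-4\cdot\frac45<0$. In both cases (\ref{goal})
holds.

It remains to treat the case that $D_0$ and $T$ are transversal at $P$. Choose
local equations $z_1$ of $D_0$ and $z_2$ of $T$. Along all other curves
through $P$ the order of $\varphi$ is divisible by $n^2$, and hence the order
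of $s$ is divisible by $n$. Since $v(z_1|_T)=1$, this shows
$$\ord_{D_0}s\equiv v(s|_T)=1\pmod n\,,$$
and therefore $\ord_{D_0}\varphi\equiv-1\pmod n$. Let $D$ be the divisor given
by the monomial valuation with $\ord_Dz_1=n$ and $\ord_Dz_2=1$. Then
$$\ord_D\varphi\equiv n\ord_{D_0}\varphi+n\equiv0\pmod{n^2}\,,$$
so that $e_D=1$. On the other hand,
$$a(D,Y,\Delta)+1=n\,(1-\delta(D_0))+(1-\delta(T))=\frac2n\,.$$
This proves (\ref{goal}).
\endproof

\begin{corollary}\label{epsilon}
Let $\varepsilon>0$ and $d\ge2$. There is a curve of genus one over a function
field of dimension $d$ such that for every equidimensional model
$f\colon X\to Y$ with $Y$ smooth and $K_X$ $\QQ$--Cartier, some exceptional
divisor over $X$ has discrepancy less than $-1+\varepsilon$.
\end{corollary}

\proof Choose $n$ with $2/n<\varepsilon$, and consider $L_A/K_A$ for an
abelian variety $A$ of dimension $d-2$. If $X$ is not log terminal, the
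assertion is clear. Otherwise it follows from Lemma~\ref{product} and
Theorem~\ref{genus one}.
\endproof

Together with \cite{Sa} and \cite{Mi}, Corollaries~\ref{curves}
and~\ref{epsilon} settle the question over function fields of surfaces for
each genus. All curves of genus $g$ have smooth flat models if and only if
$g=0$. All curves of genus $g$ with a rational point have such models if and
only if $g\le1$.

\section{Example}

We conclude by making the obstruction explicit in genus two. The curve
$y^2=x(x^4-1)$ has the automorphism $(x,y)\mapsto(-x,-iy)$. It is mixed, as
one sees from the local parameters $y$ at the origin and $x^2/y$ at infinity.
Let $\tau=s^3+t^3-1$ and $w^4=s\tau^2$. If we take the invariants $xw^2/\tau$
and $swy$ as new coordinates, the twist becomes the hyperelliptic curve
\begin{equation}\label{hyperelliptic}
y^2=\tau\,x\,(x^4-s^2)\,.
\end{equation}
By Theorem~\ref{main} it has no equidimensional terminal model.

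Near the point $P=(0,1)$ of the plane, $s$ and $\tau$ are local coordinates.
Away from the fibre over $P$, the threefold (\ref{hyperelliptic}) has only
curves of Du Val singularities, of type $A_1$ over $\tau=0$ and of type $D_6$
over $s=0$. So the form
$$\eta=\frac{ds\wedge d\tau\wedge dx}{y}$$
is regular on every model over a punctured neighbourhood of $P$. The blow--up
of the origin with weights $(1,1,1,2)$ for $(s,\tau,x,y)$ produces a divisor
along which $\eta$ has order zero. On a terminal model on which $\eta$ is
regular, such a divisor has to appear. But it is mapped to the point $P$.

Following Miranda, one would now blow up $P$. In the chart $\tau=s\tau_1$ the
equation becomes $y^2=s\tau_1x(x^4-s^2)$. The substitution
$$x=\frac s{x_1}\,,\qquad y=\frac{i\,s^2y_1}{x_1^3}$$
transforms it into
$$y_1^2=\tau_1\,x_1\,(x_1^4-s^2)\,,$$
which is (\ref{hyperelliptic}) again. The substitution interchanges the two
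fixed points of the automorphism. So each blow--up repairs the inequality of
Corollary~\ref{terminal} along $T$ for one of the two boundaries and violates
it for the other one.

\end{document}
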